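\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\bf C}}
\newcommand{\Pj}{{\bf P}}
\newcommand{\Bif}{{\cal B}{\textrm{\scriptsize if}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand\proof{\noindent{\em Proof}.\ }
\newcommand\qed{\hfill$\square$\medskip}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1}: {\it #2}\smallskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Neutral cycles, closed hypersurfaces and transcendental leaves in bifurcation loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The bifurcation locus in the moduli space of degree $d$ rational maps contains the hypersurfaces defined by a cycle of multiplier $e^{i\theta}$, together with uncountably many other germs of complex hypersurfaces. We prove that, for $d\ge4$, the former are the only closed complex hypersurfaces which it contains: every other one meets the stability locus. For $d\ge 3$, we also show that the leaf attached to a boundary point of the Mandelbrot set is Zariski dense, unless this point is a Misiurewicz or a neutral parameter. Both results rest on the transcendence of a Poincar\'e series, which appears when a leaf is differentiated in the direction of a new pole.
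\end{abstract}

\noindent Math Subject Class: 37F46; 37F10; 32H50

\section{Introduction}

By the theorem of Ma\~n\'e-Sad-Sullivan and Lyubich (\cite{MSS},\cite{Ly1}), the moduli space ${\cal M}_d$ of degree $d$ rational maps splits into a dense open set of stable maps and a bifurcation locus $\Bif$. Although nowhere dense, $\Bif$ is rich in complex subvarieties. It contains the algebraic hypersurfaces $Per_n(e^{i\theta})$ of maps having a cycle of period $n$ and multiplier $e^{i\theta}$. Bassanelli and Berteloot \cite{BB} proved that these hypersurfaces, averaged over $\theta$, equidistribute DeMarco's bifurcation current \cite{DeM1}. They also proved that, for $d=2$, the bifurcation locus is laminated by holomorphic discs in the regions where an attracting cycle is present. When this cycle is a fixed point, there is one disc for each point of the boundary of the Mandelbrot set $M$. Similar leaves exist in every degree: the maps having a quadratic-like restriction hybrid equivalent to $z^2+\kappa$, with $\kappa\in\partial M$, form local hypersurfaces inside $\Bif$.

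Locally, the hypersurfaces $Per_n(e^{i\theta})$ are thus leaves among many others, and one may ask which leaves close up. McMullen \cite{Mc1} determined the algebraic families which are stable. Our question lies at the other extreme: \emph{which closed hypersurfaces contain no stable map?} The density of stability says nothing about it, and neither would the density of hyperbolicity.\\

Our main result is a complete answer in degree $d\ge4$ (see theorem \ref{main}). For an irreducible closed analytic hypersurface $V$ of ${\cal M}_d$,
$$V\subset\Bif\quad\Longleftrightarrow\quad V\ \textrm{is a component of some}\ Per_n(e^{i\theta}).$$
Thus the only way for a single holomorphic equation to forbid stability is to impose a neutral cycle. In particular, the neutral parameters can be recovered from the set $\Bif$ alone: they form the union of the closed hypersurfaces which it contains.

Our second result concerns the leaves themselves (see theorem \ref{leaves}). For $d\ge3$ and $\kappa\in\partial M$, the hybrid class of $z^2+\kappa$ among degree $d$ rational maps is Zariski dense, unless $z^2+\kappa$ has a neutral cycle or a finite critical orbit. For instance, no polynomial equation is satisfied by all the cubic rational maps having a restriction in the hybrid class of the Feigenbaum polynomial.\\

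The proofs use the singular perturbations
$$f(z)=g(z)+\frac{\ep}{z-y}$$
of a map $g$ of degree $d-1$ with a single critical point in its Julia set. We differentiate a leaf with respect to $\ep$ at $\ep=0$ and regard the result as a function of the pole $y$. If the leaf is algebraic, so is this function. On the other hand, we identify it with a Poincar\'e series of $g$ (proposition \ref{horiz}). In the absence of neutral cycles, the singularities of this series propagate along the critical orbit, which must therefore be finite (proposition \ref{transc}). To apply this to an arbitrary hypersurface $V\subset\Bif$, we need a map $g$ such that $V$ accumulates on the degenerate map $(g,y,\ep=0)$ for \emph{every} $y$. We find it by creating two poles and exchanging their roles (theorem \ref{vertical}).

This exchange requires $d\ge4$. We do not know whether the main theorem holds in ${\cal M}_2$ or ${\cal M}_3$, and we prove nothing about subvarieties of higher codimension. The stable maps that we produce have an attracting cycle. They are hyperbolic if there are no invariant line fields; a proof of this conjecture has been proposed in \cite{YCZ}, and we do not use it.\\

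We know of no earlier result on closed hypersurfaces inside $\Bif$, but our tools have a history. The closest global statements are McMullen's theorem and its refinement by Dujardin and Favre (\cite{DF}, Theorem 2.5): in a non-isotrivial algebraic family, a critical point which is passive everywhere is preperiodic. They do not apply here, because the hypothesis $V\subset\Bif$ only yields passivity on open subsets of $V$. The laminar structure of $\Bif$ is studied in \cite{BB} and \cite{Du}, and the manifold structure of hybrid classes in \cite{Ly2} and \cite{LSW}. Representing conormal vectors by quadratic differentials and estimating their push-forward is an idea of Thurston, extended by Epstein \cite{Ep}. Series related to ours were used by Levin \cite{Le}, Makienko \cite{Ma} and Avila \cite{Av} to study transversality and instability. The description of degenerate maps by their holes is taken from DeMarco \cite{DeM2}.\\

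Section \ref{frame} gathers the background and two applications of quasiconformal surgery. In section \ref{trace} we study how a hypersurface meets the degenerate maps. Section \ref{series}, which is independent of section \ref{trace}, deals with the Poincar\'e series. The two theorems are proved in sections \ref{sectmain} and \ref{sectleaves}.

\section{The framework}\label{frame}

\subsection{Stability and neutral hypersurfaces}

We work in the space $Rat_d$ of rational maps of degree $d$. A \emph{hypersurface} is a closed analytic subset of pure codimension one. Since $PSL(2,\C)$ is connected and its orbits are three-dimensional, the irreducible hypersurfaces of ${\cal M}_d$ correspond to the irreducible invariant hypersurfaces of $Rat_d$. We denote by ${\cal N}(f)$ the number of attracting cycles of $f$.

\begin{theo}\label{thMSS}{\rm(\cite{MSS},\cite{Ly1}; see \cite{Mc2}, Chapter 4)}
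On an open subset of a holomorphic family of rational maps, the following are equivalent: ${\cal N}$ is locally constant; the (marked) critical orbits form normal families; all neutral cycles are persistent. The parameters near which these properties hold form a dense open set.
\end{theo}

A map is \emph{stable} if it is such a parameter of the full family $Rat_d$, and $\Bif$ is the set of the other maps. Hyperbolic maps are stable.

Let $p_n(f,\cdot)$ be the monic polynomial whose roots are the multipliers of the $n$-cycles of $f$, and set $Per_n(w)=\{p_n(\cdot,w)=0\}$ (see \cite{BB}, Section 2). A \emph{neutral hypersurface} is an irreducible component of some $Per_n(w)$ with $|w|=1$. No cycle is persistently neutral in $Rat_d$, so neutral hypersurfaces are contained in $\Bif$.

\begin{theo}\label{thMcS}{\rm(McMullen-Sullivan \cite{McS}, Section 6)}
Let $g\in Rat_e$ have no parabolic cycle. Its quasiconformal conjugacy class in ${\cal M}_e$ is the image, by a holomorphic map with discrete fibres, of a manifold of dimension $n_{AC}+n_{HR}+n_{LF}$. Here $n_{AC}$ counts the foliated classes of critical points with infinite orbit in the Fatou set, $n_{HR}$ the cycles of Herman rings and $n_{LF}$ the ergodic invariant line fields on the Julia set.
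\end{theo}

In an attracting basin with non-zero multiplier, foliated classes are just grand orbits. If the above dimension is $2e-2$, then the conjugacy class is open and $g$ is stable.

\subsection{Degenerate maps}

We have $Rat_d=\Pj^{2d+1}\setminus Z_d$, where $Z_d$ is the irreducible hypersurface of pairs of binary forms with a common zero. Given $h\in\Pj^{2e+1}$ and $x_1,\dots,x_m\in\Pj^1$, we denote by
$$(h;x_1,\dots,x_m)\in\Pj^{2d+1},\qquad d=e+m,$$
the point obtained by multiplying both forms of $h$ by linear forms vanishing at the $x_i$. It is symmetric in the $x_i$, which are called \emph{holes}.

Suppose that $h\in Rat_e$, $e\ge1$, that the holes are distinct, and that the $x_i$ and $h(x_i)$ are finite. The points of $\Pj^{2d+1}$ near $F=(h;x_1,\dots,x_m)$ can then be written uniquely as
\begin{equation}\label{chart}
f(z)=\tilde h(z)+\sum_{i=1}^m\frac{\ep_i}{z-\tilde x_i},
\end{equation}
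with $(\tilde h,\tilde x_i,\ep_i)$ near $(h,x_i,0)$. As $f\to F$, the map $f$ converges to $h$ locally uniformly outside the holes.

Let $p$ be an attracting fixed point of $h$ which is not a hole. It persists as an attracting fixed point $p(f)$. We say that $z$ is \emph{safe} for $F$ if its orbit $z,h(z),\dots$ converges to $p$ and contains no hole.

When the multiplier $\la$ of $p$ is non-zero, let $\varphi$ be the Koenigs function, which satisfies $\varphi\circ h=\la\varphi$ on the basin. Finitely many points of the basin are \emph{independent} if their images under $\varphi$ are non-zero and pairwise distinct in $\C^*/\la^{\bf Z}$. Their orbits are then infinite, avoid $p$, and lie in distinct grand orbits.

\begin{lem}\label{perturb}
Let $f\in Rat_d$ be close to $F$.
\begin{itemize}
\item[1)] Every critical point of $f$ is close to a critical point of $h$ or to a hole. If it is close to $x_i$, its image is close to $h(x_i)$.
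\item[2)] A fixed neighbourhood of any given safe point is attracted to $p(f)$. In particular, $f$ is hyperbolic if the critical values of $h$ and the points $h(x_i)$ are all safe.
\item[3)] Assume that $\la\ne0$ and that the orbits of the holes contain no critical point of $h$. Let ${\cal C}$ be a set of simple critical points of $h$ such that the points $h(c)$, $c\in{\cal C}$, and $h(x_i)$ are safe and independent. Then $f$ has $\#{\cal C}+2m$ critical points near ${\cal C}$ and the holes, and these are simple and independent.
\end{itemize}
\end{lem}

\proof Near $x_i$ write $f=g+\ep/(z-\tilde x_i)$, with $g$ holomorphic and close to $h$. At a critical point $z$ we have $\ep=g'(z)(z-\tilde x_i)^2$, hence $f(z)=g(z)+g'(z)(z-\tilde x_i)$. This gives 1). Assertion 2) follows from the convergence outside the holes.

In 3) we have $h'(x_i)\ne0$. So there are two simple critical points near $x_i$, with the distinct values $g(\tilde x_i)\pm2\sqrt{\ep g'(\tilde x_i)}+O(\ep)$. The Koenigs function of $f$ converges to $\varphi$ near safe points, and $\varphi$ is injective near $h(x_i)$. It therefore takes at these two critical values two distinct values whose ratio is close to $1$. The other independence conditions are open.\qed

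Applying 3) to a loxodromic M\"obius map with independent holes, we obtain in every degree $\ge2$ maps whose critical points are all simple and independent. We shall be interested in maps where one critical point is left over.

\begin{defi}
A map $g\in Rat_e$, $e\ge2$, is \underline{admissible} if it has an attracting fixed point with non-zero multiplier whose basin $B$ contains $2e-3$ simple independent critical points, and does not contain the remaining one. The latter is called the \underline{free} critical point.
\end{defi}

\subsection{Two sources of stable maps}

We use the following standard surgery (see \cite{Sh}). Let $y$ be a non-periodic point attracted by an attracting cycle of $g$, and let $\Delta$ be a small closed disc around $y$. Let $\Gamma$ be a smooth map which is $C^1$-close to $g$, and holomorphic outside $\Delta$ and near the critical points of $g$. Then $\Gamma$ is quasiregular with small dilatation, and its orbits meet $\Delta$ at most once. It is therefore conjugate, by a quasiconformal homeomorphism close to the identity, to a rational map $\tilde g$ close to $g$. The cycles of $\Gamma$ avoid $\Delta$, and ${\cal N}(\Gamma)={\cal N}(\tilde g)$.

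\begin{prop}\label{stablehole}
Let $g\in Rat_{d-1}$ be stable, $d\ge3$. Let $y$ be attracted by an attracting fixed point $p$, with $y\ne p$ and $y\ne g^j(c)$ for every critical point $c$ and every $j\ge0$. Then every $f\in Rat_d$ close to $(g;y)$ is stable.
\end{prop}

\proof Choose $\Delta$ disjoint from the closure of the critical orbits of $g$, and a cutoff function $\chi$ supported in $\Delta$ and equal to $1$ near $y$. Write $f=g_1+\ep/(z-y_1)$ as in \eqref{chart}, and apply the surgery to
$$\Gamma=g_1+(1-\chi)\,\frac{\ep}{z-y_1}.$$
Since $g$ is stable, ${\cal N}(\tilde g)={\cal N}(g)$ and the critical orbits of $\tilde g$ stay uniformly close to those of $g$. The critical orbits of $\Gamma$ thus avoid $\Delta$, and are orbits of $f$. The two other critical values of $f$ are close to $g(y)$ and converge to $p(f)$.

Every attracting cycle attracts a critical point. Hence the attracting cycles of $f$ are those of $\Gamma$, and ${\cal N}(f)={\cal N}(g)$ for all $f$ near $(g;y)$.\qed

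\begin{prop}\label{relation}
Let $W$ be a non-empty open subset of a hypersurface of $Rat_d$, and let $c(f)$ be a simple critical point depending holomorphically on $f\in W$. Assume that, for some $k$ and all $f\in W$, the point $f^k(c(f))$ belongs to an attracting cycle with non-zero multiplier. Then $W$ contains a stable map.
\end{prop}

\proof By theorem \ref{thMSS} we may shrink $W$ so that ${\cal N}$ is constant on $W$. Let $z(f)$ be the holomorphic continuation of the periodic point $f^k(c(f))$ to a neighbourhood in $Rat_d$. The equation $f^k(c(f))=z(f)$ defines a hypersurface, which coincides with $W$ near a generic point $g\in W$.

The point $y=c(g)$ is attracted and not periodic; take $\Delta$ and $\chi$ around it as above. For $f\in Rat_d$ close to $g$, Hurwitz's theorem provides a small $\delta$ such that $f^{k-1}\big(f(c(f))+\delta\big)=z(f)$. The surgery applied to $\Gamma=f+\delta\chi$ yields a map $\tilde g$ which is close to $g$ and satisfies the above equation. So $\tilde g\in W$, and ${\cal N}(f)={\cal N}(\Gamma)={\cal N}(\tilde g)={\cal N}(g)$. Thus $g$ is stable.\qed

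\section{The trace of a hypersurface on the degenerate maps}\label{trace}

Throughout this section $d\ge4$, and $V$ is an irreducible hypersurface of $Rat_d$ such that
\begin{equation}\label{H}
V\ \textrm{contains no stable map having an attracting cycle.}
\end{equation}
By lemma \ref{perturb}, $V$ avoids a neighbourhood of some point of $Z_d$. Thullen's theorem \cite{Th} asserts that a hypersurface of the complement of an irreducible hypersurface $Z$ extends across $Z$ as soon as it extends across one point of $Z$. By Chow's theorem, $\overline V\subset\Pj^{2d+1}$ is therefore the zero set of an irreducible homogeneous polynomial $I$. Lemma \ref{perturb} also shows that, when the holes are distinct,
\begin{equation}\label{nonzero}
I(h;x_1,\dots,x_m)\ne0\quad\textrm{if the critical values of $h$ and the $h(x_i)$ are safe.}
\end{equation}
The aim of the section is the following result.

\begin{theo}\label{vertical}
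There exists an admissible map $g\in Rat_{d-1}$ such that $I(g;y)=0$ for all $y\in\Pj^1$.
\end{theo}

\subsection{The components of the trace}

The \emph{trace} of $V$ is the hypersurface $\{(G,y)\,;\,I(G;y)=0\}$ of $\Pj^{2d-1}\times\Pj^1$. Each of its irreducible components either projects onto $\Pj^{2d-1}$, or has the form $V'\times\Pj^1$. In the latter case we call it \emph{vertical}. By \eqref{nonzero} we then have $V'\ne Z_{d-1}$, so that $V'\cap Rat_{d-1}$ is dense in $V'$.

We introduce two kinds of hypersurfaces of $\Pj^{2d-1}\times\Pj^1$, where $g$ ranges over $Rat_{d-1}$ and $j\ge0$:
$$A_j=\overline{\{(g,g^j(c))\,;\,c\ \textrm{critical for}\ g\}},\qquad Fix=\overline{\{(g,y)\,;\,g(y)=y\}}.$$
They are irreducible. Indeed, the maps having a given point as a critical point form an irreducible quadric, those fixing it form a hyperplane, and the connected group $PSL(2,\C)$ acts transitively on $\Pj^1$. Note that $A_0$ is not a component of the trace: by \eqref{nonzero}, $I(g;c)\ne0$ when all the critical points of $g$ are independent.

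\begin{lem}\label{comp}
Let $G=(h;x_1,\dots,x_m)\in\Pj^{2d-1}$ have distinct holes, and let $y$ be safe for $G$. Let $Y$ be a non-vertical component of the trace through $(G,y)$. Then either $Y=A_j$ for some $j\ge1$, or $y=p$ and $Y=Fix$.
\end{lem}

\proof The projection $Y\to\Pj^{2d-1}$ is a local biholomorphism on a dense open subset of $Y$, and stable maps are dense. So there is a non-empty open set $O\subset Y$, arbitrarily close to $(G,y)$, whose points $(g,y')$ have $g\in Rat_{d-1}$ stable. By lemma \ref{perturb}, $y'$ is attracted to $p(g)$.

As $(g;y')\in\overline V$, proposition \ref{stablehole} and \eqref{H} force $y'$ to equal $p(g)$ or to lie on a critical orbit. The first possibility is excluded when $y\ne p$. We conclude by Baire's theorem.\qed

\subsection{Exchanging the holes}

We now prove theorem \ref{vertical}. It is enough to find a vertical component $V'\times\Pj^1$ and a map $g\in V'\cap Rat_{d-1}$ with $2(d-1)-3$ simple independent critical points. Indeed, if the last critical point were also in the basin, \eqref{nonzero} would give $I(g;y)\ne0$ for generic $y$.

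\step{1}{The case where some $A_j$ is a component of the trace.}

Take $j\ge1$ maximal with this property. As $d-2\ge2$, we may pick $h\in Rat_{d-2}$ whose critical points are simple and independent. Let $c$ be one of them and set $x=h^j(c)$.

For generic $y$, a map close to $(h;y)$ has a critical point close to $c$, whose $j$-th iterate is close to $x$. Hence $((h;y),x)\in A_j$, and $I(h;y,x)=0$. We now exchange the holes and set $G=(h;x)$. Then $I(G;y)=0$ for all $y$, so $\{G\}\times\Pj^1$ lies in a component $Y$ of the trace.

Suppose that $Y$ is not vertical. Lemma \ref{comp} gives $Y=A_i$ with $1\le i\le j$. When $g\to G$, the critical values of $g$ accumulate only on those of $h$ and on $h(x)$. For any such limit $v$, the points $v,\dots,h^{i-2}(v)$ differ from the hole $x$. For $v=h(c)$ this is because $i\le j$, and for the other limits it follows from independence. So the fibre of $A_i$ over $G$ is contained in the finite set of the points $h^{i-1}(v)$, a contradiction.

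Thus $Y=V'\times\Pj^1$ with $G\in V'$. Any $g\in V'\cap Rat_{d-1}$ close to $G$ is suitable, by lemma \ref{perturb} applied with ${\cal C}$ the set of critical points of $h$ other than $c$.

\medskip

From now on we assume that no $A_j$ is a component. Lemma \ref{comp} then shows that
\begin{equation}\label{star}
\textrm{if $y\ne p$ is safe for $G$, every component through $(G,y)$ is vertical.}
\end{equation}
In particular, for such a point $y$, $I(G;y)=0$ implies $I(G;\cdot)\equiv0$.

\step{2}{There is a loxodromic M\"obius map $h$, with repelling fixed point $p'$, such that $I(h;p',x_1,\dots,x_{d-2})=0$ for all $x_1,\dots,x_{d-2}$.}

For a loxodromic $h$, consider the symmetric polynomial $P_h=I(h;x_1,\dots,x_{d-1})$ on $(\Pj^1)^{d-1}$. It has positive degree in each variable. By \eqref{nonzero}, each component of its zero set has one of the forms
$$\{x_i=p\},\qquad\{x_i=p'\},\qquad\{x_l=h^j(x_i)\}\quad(l\ne i,\ j\ge0).$$
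Let $G=(h;x_1,\dots,x_{d-2})$ have generic holes, so that $I(G;\cdot)\not\equiv0$. The points $h^j(x_1)$, $j\ge1$, are safe for $G$, so \eqref{star} excludes the third form when $j\ge1$. If the first form occurs, lemma \ref{comp} shows that $Fix$ is a component of the trace. Since $(G,p')\in Fix$, the second form then occurs too.

If our claim fails, it follows that every $P_h$ vanishes exactly on the diagonals. To rule this out, consider the path in $\Pj^5$ given by
$$g_\tau(z)=10\,\frac{z^2-1}{1+\tau z},\qquad -1\le\tau\le1.$$
Its endpoints are $g_1=(10(z-1);-1)$ and $g_{-1}=(-10(z+1);1)$, and its other points are quadratic maps. Let $D_\pm$ be the open discs of radius $1/2$ centred at $\pm1$. Since $|1+\tau z|\le\max|z\pm1|$, we have
$$|g_\tau(z)|\ge10\min|z\pm1|\ge\max(5,3|z|)\qquad\textrm{outside}\ D_+\cup D_-.$$
In particular $\infty$ attracts $\{|z|\ge5\}$, and this set is forward invariant. For $|\tau|<1$ it contains the critical values, because the preimage of $\{|z|<5\}$ is disconnected. At both endpoints, the image of the hole is $-20$.

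Fix distinct points $x_1,\dots,x_{d-3}$ of modulus less than $1/2$. By \eqref{nonzero}, the polynomial
$$y\longmapsto I(g_\tau;x_1,\dots,x_{d-3},y)$$
has no zero on $\partial D_+$. Its number of zeros in $D_+$ is thus independent of $\tau$. For $\tau=-1$ it vanishes at the hole $y=1$. For $\tau=1$ it has no zero in $D_+$, since no hole lies there. This contradiction proves the claim.

\step{3}{End of the proof.}

Take $h$ as in step 2 and fix points $x_1,\dots,x_{d-2}$ which are independent for $h$. The polynomial $g\mapsto I(g;x_1,\dots,x_{d-2})$ on $\Pj^5$ vanishes at $(h;p')$. By \eqref{nonzero} it does not vanish identically on $Z_2$. It therefore vanishes at quadratic maps $g_0$ arbitrarily close to $(h;p')$.

Such a map $g_0$ has an attracting fixed point with non-zero multiplier, in whose basin the $x_i$ are still independent. So is any nearby configuration. Using \eqref{star} to move the holes one at a time, we get $I(g_0;x_1',\dots,x_{d-2}')=0$ for all nearby configurations, and hence for all configurations.

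By Fatou's theorem, the basin of $g_0$ contains a critical point $c_0$ at which the Koenigs function does not vanish. Let $G=(g_0;x_1',\dots,x_{d-3}')$ have generic holes. By \eqref{star}, $\{G\}\times\Pj^1$ lies in a vertical component $V'\times\Pj^1$. Any $g\in V'\cap Rat_{d-1}$ close to $G$ is suitable, by lemma \ref{perturb} applied with ${\cal C}=\{c_0\}$.\qed

\section{The Poincar\'e series of an admissible map}\label{series}

In this section $g\in Rat_e$ is admissible and its attracting fixed point is $\infty$. We denote the basin by $B$ and its complement by $K$. The critical points are $c_1,\dots,c_N$, where $N=2e-2$ and $c_N=c$ is the free one. We set $v_i=g(c_i)$ and $v=v_N$. All these points are finite, and the poles of $g$ are simple.

Let $U_0$ be a large disc whose boundary avoids the critical orbits, and set $U_n=g^{-n}(U_0)$. Then $U_{n+1}\Subset U_n$ and $\bigcap U_n=K$.

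\subsection{Construction}

The push-forward of quadratic differentials acts on functions by
$$g_*\psi(z)=\sum_{g(w)=z}\frac{\psi(w)}{g'(w)^2}.$$
It satisfies $\int_E|g_*\psi|\le\int_{g^{-1}(E)}|\psi|$. For $(a_i)\in\C^N$ we set
$$\psi(z)=\sum_{i=1}^N\frac{a_i}{z-v_i},\qquad q=\sum_{n\ge0}g^n_*\psi.$$
The iterated preimages of a small disc in $B\setminus\{\infty\}$ are disjoint and stay in a bounded set. So the series converges in $L^1_{loc}(B\setminus\{\infty\})$. Its sum is meromorphic there, with at most simple poles on the orbits of $v_1,\dots,v_{N-1}$. Moreover
\begin{equation}\label{funct}
q=\psi+g_*q,
\end{equation}
\begin{equation}\label{flux}
\int_{U_n\setminus U_{n+1}}|q|\le\int_{U_n\setminus K}|\psi|\longrightarrow0\qquad(n\to\infty).
\end{equation}

\begin{lem}\label{choice}
There is a non-zero $(a_i)$ such that $a_i=-q(c_i)/g''(c_i)$ for all $i<N$. For this choice, $q$ is holomorphic on $B\setminus\{\infty\}$, is not identically zero, and is $O(1/z)$ at infinity.
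\end{lem}

\proof By independence, $q$ is holomorphic at the preimages of $v_i$ when $i<N$. By \eqref{funct}, its residue at $v_i$ is then $a_i+q(c_i)/g''(c_i)$. The vanishing of these residues amounts to $N-1$ linear conditions on $N$ unknowns.

Once they are satisfied, \eqref{funct} shows by induction on $j$ that $q$ has no pole at $g^j(v_i)$. It also shows that $q\not\equiv0$, because $\psi\not\equiv0$.

A large $z$ has one large preimage $w$, and the others are close to the finite poles of $g$. Hence $q(z)=q(w)/g'(w)^2+O(1/z)$. Since $z/w$ and $g'(w)$ have the same limit, of modulus $>1$, we get $|zq(z)|\le C+\theta|wq(w)|$ for some $\theta<1$. Thus $zq(z)$ is bounded near infinity.\qed

We fix this choice. For $u$ holomorphic near $K$ we define
$$\ell(u)=a_Nu(c)+\frac1{2\pi i}\int_{\partial U_n}\frac{q\,u}{g'}\,dz,$$
which does not depend on $n$ when $n$ is large. Tangent vectors to $Rat_e$ at $g$ are rational functions with no pole on $K$, so $\ell$ applies to them.

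\begin{lem}\label{ell}
The linear form $\ell$ is non-zero on $T_gRat_e$. If $y\in B\setminus\{\infty\}$ is neither a critical point nor a pole of $g$, then
\begin{equation}\label{ellpole}
\ell\Big(\frac1{z-y}\Big)=\sum_{i=1}^N\frac{a_i}{c_i-y}-\frac{q(y)}{g'(y)}.
\end{equation}
\end{lem}

\proof We compute the integral by residues outside $U_n$. If $u=O(1/z)$ there is no residue at infinity. The residue at $c_i$, $i<N$, is $-a_iu(c_i)$. This gives \eqref{ellpole}.

Now move the $e-1$ finite poles of $g$ and their residues. We obtain an $N$-dimensional space of tangent vectors $u=O(1/z)$ for which $u/g'$ is regular at these poles. On this space $\ell(u)=\sum_{i=1}^N a_iu(c_i)$. If all the $u(c_i)$ vanish, then $u/g'$ is entire and tends to zero at infinity, so $u=0$. Hence $u\mapsto(u(c_i))_i$ is onto $\C^N$, and $\ell\ne0$.\qed

\subsection{The series is conormal to the leaves}

We say that $g$ is \emph{rigid} if $K$ is the Julia set, all the cycles in $K$ are repelling, and $K$ carries no invariant line field.

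\begin{prop}\label{horiz}
Let $g$ be rigid. Let $f_t=g+t^mu+O(t^{m+1})$, $m\ge1$, be a holomorphic family of maps defined on a neighbourhood of $K$, and let $c_t$ be the critical point of $f_t$ near $c$. Assume that the orbit of $c_t$ stays in any given neighbourhood of $K$ when $t$ is small. Then $\ell(u)=0$.
\end{prop}

\proof Set $U=U_n$ and $U'=U_{n+1}$, with $n$ so large that the $f_t$ are defined near $\overline U$ and that $\overline U$ contains no $c_i$ or $v_i$ with $i<N$. For small $t$, the map $f_t$ is proper from $U'_t=U\cap f_t^{-1}(U)$ onto $U$. Its only critical point $c_t$ never leaves $U'_t$.

\step{1}{A conjugacy.}

Near $\partial U'$ the map $f_t^{-1}\circ g$ is defined and equals $id+O(t^m)$. Interpolating with a cutoff function, we get a smooth holomorphic motion $H_t=id+O(t^m)$ of $\Pj^1\setminus U'$. It is the identity outside $U$ and satisfies $f_t\circ H_t=H_t\circ g$ on $\partial U'$.

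Since $c$ and $c_t$ do not escape, this equation extends $H_t$ to $B$ by successive lifts through unbranched coverings. As $B$ is dense, the $\la$-lemma \cite{MSS} extends it to a holomorphic motion of $\Pj^1$ by quasiconformal maps. By continuity, $f_t\circ H_t=H_t\circ g$ on $\overline{U'}$.

The Beltrami coefficient of $H_t$ is $g$-invariant on $U'$. It vanishes almost everywhere on $K$ by rigidity. On $U\setminus K$ it is obtained by pulling back its values on $U\setminus U'$. It therefore equals $t^m\mu+O(t^{m+1})$ in $L^\infty$, where $\mu$ is invariant on $U'$ and vanishes on $K$. By the Ahlfors-Bers theorem, $H_t=id+t^m\alpha+O(t^{m+1})$, where $\alpha$ belongs to $W^{1,p}_{loc}$ for all $p<\infty$ and $\bar\partial\alpha=\mu$. Differentiating the conjugacy equation we get
$$u=\alpha\circ g-g'\alpha\quad\textrm{on}\ \overline{U'},\qquad\textrm{and in particular}\quad\alpha(v)=u(c).$$

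\step{2}{Integration by parts.}

The sets $g^{-j}(U\setminus U')$, $j\ge0$, partition $U\setminus K$. The invariance of $\mu$ and its vanishing on $K$ thus give $\int_{U\setminus U'}q\mu=\int_U\psi\mu$, the integrals being taken with respect to area. The only pole of $\psi$ in $U$ is $v$. Stokes' formula on $U\setminus U'$ and on $U$ yields
$$\int_{\partial U}q\alpha\,dz-\int_{\partial U'}q\alpha\,dz=2i\int_U\psi\mu=\int_{\partial U}\psi\alpha\,dz-2\pi i\,a_N\alpha(v).$$
On the other hand, by \eqref{funct} and a change of variable,
$$\int_{\partial U}(q-\psi)\alpha\,dz=\int_{\partial U'}q\,\frac{\alpha\circ g}{g'}\,dz=\int_{\partial U'}q\alpha\,dz+\int_{\partial U'}\frac{q\,u}{g'}\,dz.$$
Comparing these two identities gives $\ell(u)=0$.\qed

\subsection{Transcendence}

\begin{prop}\label{transc}
Let $g$ be rigid.
\begin{itemize}
\item[1)] If $q$ is the restriction of a rational function, its poles at periodic points of $K$ are at most simple.
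\item[2)] If the orbit of $c$ is infinite, then $q$ is not the restriction of a rational function. If moreover $B$ is connected, then $q$ is not algebraic.
\end{itemize}
\end{prop}

\proof 1) Let $z_0\in K$ have period $n$ and multiplier $\rho$. Since $z_0\in\partial B$, a linearizing neighbourhood of $z_0$ contains a small closed disc $D$ lying in some $U_j\setminus U_{j+1}$. Its $i$-th image under the local inverse of $g^n$ lies in $U_{j+in}\setminus U_{j+in+1}$. This image is at distance $\asymp|\rho|^{-i}$ from $z_0$ and has area $\asymp|\rho|^{-2i}$. If $q$ had a pole of order at least two at $z_0$, the integrals of $|q|$ over these sets would be bounded below, contradicting \eqref{flux}.

2) Assume that $q$ is rational, or that $B$ is connected and $q$ is algebraic. We continue \eqref{funct} analytically. Every branch of $q$ at a generic point $z$ then satisfies \eqref{funct} with suitable branches at the preimages of $z$. Conversely, every branch at a generic point $w$ occurs in such an equation at $g(w)$.

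If some branch is ramified over a point of $\C$, let $\Sigma\subset\C$ be the set of all such points. Otherwise $q$ is rational, and we let $\Sigma$ be its set of poles. In both cases $\Sigma$ is finite, and it is non-empty by lemma \ref{choice}. If $z\in\C$ is not a critical value, the equation shows that:
\begin{itemize}
\item[a)] if $z\in\Sigma$, then some preimage of $z$ is in $\Sigma$;
\item[b)] if exactly one preimage of $z$ is in $\Sigma$, then $z\in\Sigma$.
\end{itemize}
By a), each point of $\Sigma$ is periodic or lies on the orbit of a critical value. These orbits are infinite, pairwise disjoint and contained in $\C$.

Suppose that one of them meets $\Sigma$, and let $w$ be its last point in $\Sigma$. Then $g(w)$ is not a critical value. Its other preimages are neither periodic nor postcritical, so they are not in $\Sigma$. By b) we get $g(w)\in\Sigma$, which is absurd. Hence $\Sigma$ consists of periodic points and, by a), is a union of cycles. These cycles lie in $K$ and are repelling.

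Consider the Puiseux expansions of all the branches at the points of one of these cycles, of multiplier $\rho$. Let $\beta$ be the smallest non-integer exponent which occurs in the ramified case, and the smallest exponent which occurs in the rational case. For $w$ in the cycle, let $A(w)$ be the largest modulus of a coefficient of exponent $\beta$ at $w$. Only the periodic preimage contributes to this exponent in \eqref{funct}, so
$$A(g(w))=A(w)\,|g'(w)|^{-2-\beta}.$$
Going once around the cycle we find $|\rho|^{2+\beta}=1$, that is, $\beta=-2$. This is impossible in the ramified case, and it contradicts 1) in the rational case.\qed

\section{Hypersurfaces in the bifurcation locus}\label{sectmain}

\begin{theo}\label{main}
Let $d\ge4$ and let $V$ be an irreducible closed analytic hypersurface of $Rat_d$ or of ${\cal M}_d$. Then either $V$ is a component of $Per_n(w)$ for some $n\ge1$ and some $|w|=1$, or $V$ contains a stable map having an attracting cycle. In particular, $V\subset\Bif$ if and only if $V$ is neutral.
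\end{theo}

\proof We work in $Rat_d$, assume \eqref{H}, and show that $V$ is neutral. Let $g$ be given by theorem \ref{vertical}. We place its attracting fixed point at infinity and use the notation of section \ref{series}.

In what follows, $y\in B$ is generic, that is, outside a countable set. In particular it lies in no critical grand orbit and is not a preimage of infinity. Since $(g;y)\in\overline V$, proposition \ref{stablehole} shows that $g$ is not stable. By lemma \ref{perturb}, for $f\in Rat_d$ close to $(g;y)$, all the critical points except the continuation $c(f)$ of $c$ are attracted to $p(f)$. Therefore, by \eqref{H},
\begin{equation}\label{notattr}
\textrm{for $f\in V$ close to $(g;y)$, no attracting cycle attracts $c(f)$.}
\end{equation}
For such $f$, the point $p(f)$ is thus the only attracting periodic point.

\step{1}{If $g$ has a neutral cycle, then $V$ is neutral.}

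Let $z_0$ be a neutral point of period $n$. For $f$ near $(g;y)$, let $\Pi(f)$ be the product of the values of $(f^n)'$ at the fixed points of $f^n$ near $z_0$, counted with multiplicity. This function is holomorphic and has modulus $1$ at $(g;y)$. On $V$, none of its factors has modulus less than $1$. By the maximum principle on $\overline V$, they all have modulus $1$ on $V$ near $(g;y)$.

So, on an open subset of $V$, some root of some $p_{n'}(f,\cdot)$ is a holomorphic function of modulus one. It is a constant $w$, and $V\subset Per_{n'}(w)$.

\medskip

We now assume that $g$ has no neutral cycle and seek a contradiction. As $g$ is not stable, it has no attracting cycle in $K$. By theorem \ref{thMcS}, in which $n_{AC}\ge N-1$, it has no Herman ring and no invariant line field on its Julia set. Thus $g$ is rigid.

\step{2}{The free critical orbit stays close to that of $g$.}

Let $t\mapsto f_t$ be a small holomorphic disc in $\overline V$, with $f_0=(g;y)$ and $f_t\in Rat_d$ for $t\ne0$. Set $c_t=c(f_t)$. By \eqref{notattr}, the functions $t\mapsto f_t^n(c_t)$ omit a fixed neighbourhood of infinity. They are thus uniformly bounded and extend holomorphically to $t=0$. Since the orbit of $c$ avoids the hole, an induction on $n$ shows that their value at $0$ is $g^n(c)$. The Schwarz lemma now gives
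\begin{equation}\label{schwarz}
|f_t^n(c_t)-g^n(c)|\le C|t|\qquad\textrm{for all}\ n\ge0.
\end{equation}
Hence proposition \ref{horiz} applies to every such disc.

\step{3}{The series $q$ is rational.}

Let $g_s=g+su_0+O(s^2)$ be a generic line through $g$ in $\Pj^{2d-1}$. Then $I(g_s;y)$ is not identically zero in $(s,y)$, and $\ell(u_0)\ne0$ by lemma \ref{ell}. We set
\begin{equation}\label{slope}
a(y)=-\frac1{\ell(u_0)}\,\ell\Big(\frac1{z-y}\Big).
\end{equation}
Evaluating $I$ on $g_s+\ep/(z-y)$, after clearing denominators, gives a polynomial $S(s,\ep,y)$ with $S(0,0,y)\equiv0$. Let $S_\nu(s,\ep,y)$ be its non-zero homogeneous part of lowest degree $\nu\ge1$ in $(s,\ep)$.

For generic $y$, the plane curve $\{S(\cdot,\cdot,y)=0\}$ does not contain the axis $\ep=0$, and its tangent cone at the origin is $\{S_\nu(\cdot,\cdot,y)=0\}$. Each line of this cone is tangent to a branch
$$(s,\ep)=t^m(s_0,\ep_0)+O(t^{m+1}),\qquad(s_0,\ep_0)\ne(0,0).$$
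This branch is a disc as in step 2, and near $K$ we have
\begin{equation}\label{branch}
f_t=g+t^m\Big(s_0u_0+\frac{\ep_0}{z-y}\Big)+O(t^{m+1}).
\end{equation}
By proposition \ref{horiz}, $\ep_0\ne0$ and $s_0=a(y)\ep_0$. The tangent cone therefore consists of one line:
$$S_\nu(s,\ep,y)=C(y)\,\big(s-a(y)\ep\big)^\nu.$$
The coefficients of $s^\nu$ and $s^{\nu-1}\ep$ are polynomials in $y$, so $a$ is the restriction to $B$ of a rational function. By \eqref{ellpole}, so is $q$.

\step{4}{End of the proof.}

By proposition \ref{transc}, some iterate $z_0=g^k(c)$ is a repelling periodic point. Let $n$ be its period. By \eqref{schwarz}, along every disc as in step 2, the orbit of $f_t^k(c_t)$ stays close to the cycle of $z_0$. So $f_t^k(c_t)$ is the continuation of $z_0$. By curve selection, $f^{k+n}(c(f))=f^k(c(f))$ for all $f\in V$ near $(g;y)$.

We claim that the multiplier $\rho$ of this cycle is not constant along the branch \eqref{branch} when $y$ is generic. Its variation at order $t^m$ is
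$$\ep_0\Big(a(y)\,\delta(u_0)+\delta\Big(\frac1{z-y}\Big)\Big),$$
where $\delta(u)$ is the sum of $\rho\sum_ju'(z_j)/g'(z_j)$ and of a fixed linear combination of the $u(z_j)$, the $z_j$ being the points of the cycle. As a rational function of $y$, the second term has a double pole at $z_0$. By \eqref{ellpole} and proposition \ref{transc}, $a$ has at most a simple pole there. The sum is thus not identically zero, which proves the claim.

Consequently the algebraic variety
$$\{(f,c')\,;\ f\in V,\ c'\ \textrm{critical for}\ f,\ f^{k+n}(c')=f^k(c')\}$$
has an irreducible component which dominates $V$, on which $c'$ is generically simple, and on which the regular function $\rho=(f^n)'(f^k(c'))$ is not constant. A non-constant regular function omits only finitely many values. Hence $0<|\rho|<1$ on a non-empty open subset of this component. Proposition \ref{relation} then provides a stable map in $V$ with an attracting cycle, in contradiction with \eqref{H}.\qed

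\begin{cor}
Let $d\ge4$.
\begin{itemize}
\item[1)] A point of ${\cal M}_d$ lies on a closed hypersurface contained in $\Bif$ if and only if it has a neutral cycle.
\item[2)] If a holomorphic function on ${\cal M}_d$ does not vanish at any stable map, its zero set is a finite union of neutral hypersurfaces.
\item[3)] Only neutral hypersurfaces occur in the Siu decomposition of a positive closed $(1,1)$-current on $Rat_d$ supported in $\Bif$.
\end{itemize}
\end{cor}

\proof These statements follow directly from theorem \ref{main}. The finiteness in 2) comes from the theorems of Thullen and Chow, applied to the whole zero set as in section \ref{trace}.\qed

\section{Transcendence of the leaves}\label{sectleaves}

For $\kappa\in\partial M$, let ${\cal H}_d(\kappa)$ be the set of maps in $Rat_d$ having a quadratic-like restriction hybrid equivalent to $z^2+\kappa$ (see \cite{DH}). Lyubich proved that hybrid classes are complex submanifolds of codimension one in the space of quadratic-like germs (\cite{Ly2}, Section 4). In a holomorphic family of quadratic-like maps, the parameters in a given hybrid class are therefore locally the zeros of one holomorphic function.

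\begin{theo}\label{leaves}
Let $d\ge3$ and $\kappa\in\partial M$. If $z^2+\kappa$ has a neutral cycle or a finite critical orbit, then ${\cal H}_d(\kappa)$ lies in an algebraic hypersurface. Otherwise ${\cal H}_d(\kappa)$ is Zariski dense in $Rat_d$.
\end{theo}

\proof Hybrid equivalence preserves critical orbit relations and, by \cite{Na}, neutral multipliers. This gives the first assertion. Assume now that $z^2+\kappa$ has no neutral cycle and an infinite critical orbit.

For small $\tau\ne0$, the maps $(z^2+s)/(1+\tau z)$ restrict to a Mandelbrot-like family in $s$ (\cite{DH}, Chapter IV). One of them, say $g$, is thus in ${\cal H}_2(\kappa)$. It is admissible, $K$ is the filled Julia set of its quadratic-like restriction, and $B$ is connected. As $\kappa\in\partial M$, the Julia set of $z^2+\kappa$ carries no invariant line field (\cite{Mc2}, Chapter 4). Hence $g$ is rigid, and $q$ is not algebraic by proposition \ref{transc}.

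Choose large distinct points $y_1^0,\dots,y_{d-2}^0$ and consider the maps
$$f=\tilde g+\sum_{i=1}^{d-2}\frac{\ep_i}{z-y_i},\qquad(\tilde g,y_i,\ep_i)\ \textrm{near}\ (g,y_i^0,0).$$
They have quadratic-like restrictions near $K$. Let $L$ be the set of parameters for which this restriction is hybrid equivalent to $z^2+\kappa$. It contains the parameters with $\tilde g=g$ and all $\ep_i=0$. Filled Julia sets depend upper semicontinuously on the parameter, so proposition \ref{horiz} applies to every analytic disc of $L$ centred at one of these points.

Since $\ell\ne0$ on $T_gRat_2$, the set $L$ does not contain the subspace $\{\ep_1=\dots=\ep_{d-2}=0\}$. So $L$ is a hypersurface with no component inside a hyperplane $\{\ep_i=0\}$.

Suppose that ${\cal H}_d(\kappa)$ is not Zariski dense. Then a non-zero polynomial in $(\tilde g,y_i,\ep_i)$ vanishes on $L$. If $d>3$, divide it by the highest possible power of $\ep_{d-2}$; the quotient still vanishes on $L$. Then set $\ep_{d-2}=0$ and give $y_{d-2}$ a generic value. We obtain a non-zero polynomial vanishing on the corresponding set $L$ in degree $d-1$. We may thus assume that $d=3$.

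Restricting to a generic line $g_s=g+su_0+O(s^2)$, we get a non-zero polynomial $S(s,\ep,y)$ which vanishes on $L$. Let $S_\nu$ be its lowest homogeneous part in $(s,\ep)$. For $y$ near $y_1^0$, the slice of $L$ by the $(s,\ep)$-plane contains a curve through the origin. By proposition \ref{horiz}, this curve is tangent to the line $s=a(y)\ep$, with $a$ given by \eqref{slope}. Hence
$$S_\nu(a(y),1,y)=0$$
on an open subset of $B$. So $a$ is algebraic and, by \eqref{ellpole}, so is $q$. This is a contradiction.\qed

\begin{thebibliography}{DeM2}

\bibitem[Av]{Av} A. Avila, {\it Infinitesimal perturbations of rational maps}, Nonlinearity 15 (2002).

\bibitem[BB]{BB} G. Bassanelli, F. Berteloot, {\it Lyapunov exponents, bifurcation currents and laminations in bifurcation loci}, Math. Ann. 345 (2009).

\bibitem[DeM1]{DeM1} L. DeMarco, {\it Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).

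\bibitem[DeM2]{DeM2} L. DeMarco, {\it Iteration at the boundary of the space of rational maps}, Duke Math. J. 130 (2005).

\bibitem[DH]{DH} A. Douady, J. H. Hubbard, {\it On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

\bibitem[Du]{Du} R. Dujardin, {\it Cubic polynomials: a measurable view on parameter space}, in Complex Dynamics: Families and Friends, A K Peters (2009).

\bibitem[DF]{DF} R. Dujardin, C. Favre, {\it Distribution of rational maps with a preperiodic critical point}, Amer. J. Math. 130 (2008).

\bibitem[Ep]{Ep} A. Epstein, {\it Infinitesimal Thurston rigidity and the Fatou-Shishikura inequality}, arXiv:math/9902158.

\bibitem[Le]{Le} G. Levin, {\it On an analytic approach to the Fatou conjecture}, Fund. Math. 171 (2002).

\bibitem[LSW]{LSW} M. Lin, W. Shen, Y. Wang, {\it Complex analytic structure of hybrid classes of generalized polynomial-like mappings}, arXiv:2610.25983.

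\bibitem[Ly1]{Ly1} M. Lyubich, {\it Some typical properties of the dynamics of rational mappings}, Russian Math. Surveys 38 (1983).

\bibitem[Ly2]{Ly2} M. Lyubich, {\it Feigenbaum-Coullet-Tresser universality and Milnor's hairiness conjecture}, Ann. of Math. 149 (1999).

\bibitem[Ma]{Ma} P. Makienko, {\it Remarks on the Ruelle operator and the invariant line fields problem II}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem[MSS]{MSS} R. Ma\~n\'e, P. Sad, D. Sullivan, {\it On the dynamics of rational maps}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[Mc1]{Mc1} C. McMullen, {\it Families of rational maps and iterative root-finding algorithms}, Ann. of Math. 125 (1987).

\bibitem[Mc2]{Mc2} C. McMullen, {\it Complex dynamics and renormalization}, Ann. of Math. Studies 135, Princeton (1994).

\bibitem[McS]{McS} C. McMullen, D. Sullivan, {\it Quasiconformal homeomorphisms and dynamics III}, Adv. Math. 135 (1998).

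\bibitem[Na]{Na} V. A. Naishul, {\it Topological invariants of analytic and area-preserving mappings and their application to analytic differential equations in $\C^2$ and $\C\Pj^2$}, Trans. Moscow Math. Soc. (1983).

\bibitem[Sh]{Sh} M. Shishikura, {\it On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[Th]{Th} P. Thullen, {\it \"Uber die wesentlichen Singularit\"aten analytischer Funktionen und Fl\"achen im Raume von $n$ komplexen Ver\"anderlichen}, Math. Ann. 111 (1935).

\bibitem[YCZ]{YCZ} Z. Ye, Z. Chen, X. Zhao, {\it No invariant line fields. Part II. Rational maps}, preprint (2026), as cited by N. Gao and W. Peng in arXiv:2612.49748.

\end{thebibliography}

\end{document}
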